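\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[equation]{Definition}

\def\C{\mathbb C}\def\Z{\mathbb Z}\def\P{\mathbb P}
\def\O{\mathcal O}\def\K{\mathcal K}
\def\cA{\mathcal A}\def\cB{\mathcal B}\def\cE{\mathcal E}\def\cF{\mathcal F}
\def\cG{\mathcal G}\def\cI{\mathcal I}\def\cL{\mathcal L}\def\cQ{\mathcal Q}
\def\cR{\mathcal R}\def\cS{\mathcal S}\def\cT{\mathcal T}\def\cU{\mathcal U}
\def\cV{\mathcal V}\def\cX{\mathcal X}\def\cY{\mathcal Y}
\def\sC{\mathscr C}\def\sD{\mathscr D}\def\sP{\mathscr P}\def\sW{\mathscr W}
\def\KP{\mathcal{KP}}\def\hGO{\widehat G_\O}\def\gl{\mathfrak{gl}}
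\def\Coh{\mathrm{Coh}}\def\Gr{\mathrm{Gr}}\def\Tor{\mathrm{Tor}}\def\Quot{\mathrm{Quot}}
\def\IC{\mathrm{IC}}\def\Sym{\mathrm{Sym}}\def\Map{\mathrm{Map}}\def\Aut{\mathrm{Aut}}
\def\Hom{\mathrm{Hom}}\def\RHom{\mathrm{RHom}}\def\Ext{\mathrm{Ext}}\def\cHom{\mathcal Hom}
\def\la{\langle}\def\ra{\rangle}
\DeclareMathOperator*{\colim}{colim}

\begin{document}
\title{S-duality for Koszul-perverse sheaves at a conformal unitary node}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Cautis and Williams proposed the category $\KP_{G,N}$ of Koszul-perverse coherent sheaves as a definition of the half-BPS line defects of a 4d $\mathcal N=2$ gauge theory. We prove that this category obeys S-duality whenever the gauge group has a factor $GL_n$ with $2n$ fundamental flavors. The rest of the theory is arbitrary, and the flavors may themselves be gauged. The duality is a t-exact monoidal equivalence which, for $n\ge2$, takes the fundamental Wilson line to a line of nonzero magnetic charge. In particular, reflection at a balanced sink of any quiver preserves the canonical basis of the quantized $K$-theoretic Coulomb branch. The proof exhibits both sides as localizations of one category of sheaves on derived Quot schemes.
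\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $H$ be a connected complex reductive group, and let $W$ and $N_0$ be finite-dimensional representations of $H$ with $\dim W=2n$. Put $V=\C^n$ and
\[
G=GL(V)\times H,\qquad N=\Hom(W,V)\oplus N_0,\qquad N^\dagger=\Hom(V,W)\oplus N_0 .
\]
The pairs $(G,N)$ and $(G,N^\dagger)$ define 4d $\mathcal N=2$ gauge theories in which the beta function of $SU(n)$ vanishes. This paper constructs an S-duality between their categories of line defects. There are three reasons to want one.
\begin{enumerate}
\item A correct definition of line defects must be invariant under duality, although the definition in \cite{CW} refers to a chosen Lagrangian.
\item It gives symmetries of canonical bases of Coulomb branches, for quivers of any type, which mix electric and magnetic charges.
\item Its construction describes these categories by projective varieties of flags, in place of the affine Grassmannian of $GL_n$.
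\end{enumerate}

Let $\cR_{G,N}$ be the derived space of triples of \cite{BFN,CW}. It is acted on by the group $\hGO$, which extends $G_\O$ by loop rotation and by scaling on $N$. Cautis and Williams equip the convolution category $\Coh^{\hGO}(\cR_{G,N})$ with a t-structure whose heart $\KP_{G,N}$ is monoidal and of finite length. A simple object is supported over the closure of one orbit $\Gr_\lambda\subset\Gr_G$, and we call $\lambda$ its magnetic charge. Wilson lines are the twists of the unit by representations of $G$.

\begin{Theorem}[cf. Theorem \ref{thm:S}, Proposition \ref{prop:wilson}]\label{thm:main}
There is a t-exact monoidal equivalence of triangulated categories
\[
S:\Coh^{\hGO}(\cR_{G,N})\xrightarrow{\ \sim\ }\Coh^{\hGO}(\cR_{G,N^\dagger}),
\]
and hence a monoidal equivalence $\KP_{G,N}\cong\KP_{G,N^\dagger}$. It commutes with loop and Koszul shifts and fixes the Wilson lines of $H$. If $n\ge2$, it takes the Wilson line $V$ to a simple object whose magnetic charge is the coweight $(1,0,\dots,0,-1)$ of $GL_n$.
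\end{Theorem}

The last assertion distinguishes $S$ from a change of polarization of $N\oplus N^\vee$, which would preserve Wilson lines.

\subsection{S-duality of line defects}
When $H$ is trivial, the automorphism $g\mapsto (g^{-1})^{T}$ identifies $N^\dagger$ with $N$.

\begin{Corollary}
For $n\ge 2$ the category $\KP_{GL_n,(\C^n)^{\oplus 2n}}$ has a monoidal autoequivalence taking the fundamental Wilson line to a simple object of magnetic charge $(1,0,\dots,0,-1)$.
\end{Corollary}

This duality was discovered by Seiberg and Witten for $n=2$ \cite{SW}, and is the basic move in the dualities of unitary quivers \cite{Wit,Gai}. Its action on line defects has been studied through Toda theory \cite{GL,LF}. In rank one, a related symmetry of Grothendieck rings comes from their identification with skein algebras \cite{AKS}. The analogous statement for adjoint matter is \cite[Conj.~1.6]{CW}, toward which Dhillon, Fedorov and Pantev have obtained an equivalence over the locus of smooth cameral covers \cite{DFP}. We do not address that conjecture.

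\subsection{Reflections and canonical bases}
Consider a quiver with dimension vector $v$ and framing vector $w$. A sink $i$ is balanced if $2v_i=w_i+\sum_{j\to i}v_j$. Letting $H$ be the gauge group at the other vertices gives the following.

\begin{Corollary}
Reversing all arrows at a balanced sink, including the framing arrows, gives a monoidal equivalence $S$ of Koszul-perverse categories. The induced isomorphism of quantized $K$-theoretic Coulomb branches identifies their canonical bases.
\end{Corollary}

No condition is placed on the rest of the quiver. For unframed Dynkin quivers, Cautis and Vasserot \cite{CV} relate Koszul-perverse sheaves to quiver Hecke algebras, whose own reflection functors are constructed in \cite{KKOP2,Mur}. Their hypothesis that the dimension vector be strictly dominant excludes balanced vertices, and we make no use of quiver Hecke algebras.

\subsection{Hall categories and windows}
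A point of $\cR_{H,N_0}$ determines two lattices in $W(\!(t)\!)$. After multiplying the second by a power of $t$ they are nested, say $L'\subset L$. Let $\cQ$ be the derived stack of intermediate lattices $L'\subset M\subset L$. It is open in the stack of maps from $L/L'$ to a torsion module, and also in the stack of maps from a torsion module to $L/L'$. These two stacks have Hall categories, in which we find monoidal subcategories $\sW$ and $\sW^\dagger$ with
\[
\sW\ \cong\ \Coh(\cQ)\ \cong\ \sW^\dagger .
\]
We show that the composite is monoidal (Section \ref{sec:reflection}) and t-exact (Section \ref{sec:S}). The main step is that the two Coulomb categories are recovered from $\sW$ and $\sW^\dagger$ by inverting the same object (Section \ref{sec:localization}).

Several ingredients come from earlier work. The two descriptions of $\cQ$ are the reflection of \cite{BGP}. Windows and the weight argument of Lemma \ref{lem:vanish} go back to \cite{Tel,HL}; see \cite{Tod,MN} for Quot schemes. Lemma \ref{lem:flop} is modeled on the Grassmannian flop of \cite{BLV}. For pure $GL_n$ theory, the functor from nilpotent cones to the affine Grassmannian appears in \cite{FF,SVV}, and the window of width $2n$ is visible in $K$-theory in \cite{CW1,FF}. Maps from $K$-theoretic Hall algebras to Coulomb branches are studied in \cite{JN}, and Koszul-perverse t-structures on Hall categories in \cite{Cau}. Inverting objects by a colimit follows \cite{KKOP1}.

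\subsection{Further directions}
We do not prove braid relations among the dualities at different vertices, and we do not treat $SL_n$ in place of $GL_n$. We construct the monoidal structure of $S$ on homotopy categories, which suffices for the abelian hearts, and do not discuss higher coherences.

\subsection{An abelian example}
Let $n=1$, with $H$ trivial and $N_0=0$. Over $L'=tL$ the reduced locus of $\cQ$ is the variety of subspaces $K\subset W$, namely $\mathrm{pt}\sqcup\P^1\sqcup\mathrm{pt}$. The two points give the monopoles of charges $\pm1$. The objects to be inverted are $\O_{\P^1}$ and $\O_{\P^1}(-1)$, and their ratio becomes the Wilson line. In one description the Wilson line comes from $W/K$, and in the other from $K$. For $n=1$ these determine each other through $\det W$. For $n\ge2$ the bundles $K$ and $W/K$ on $\Gr(n,2n)$ no longer fit in the same window, and the discrepancy is the magnetic line of Theorem \ref{thm:main}.

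\section{Conventions}\label{sec:conv}

We fix notation and record what is used from \cite{CW}. Throughout $m=2n$, $\O=\C[[t]]$ and $\K=\C(\!(t)\!)$.

\subsection*{Geometric conventions}
\begin{itemize}
\item Stacks are derived. They lie over the classifying stack of loop rotation and scaling, and products are taken over it. The element $t$ has loop weight one, and $\doteq$ means isomorphism up to a loop shift.
\item We tensor $V$ with the scaling character, so that a point of $\Hom(W,V)_\O/\hGO$ is an honest map of bundles on the disk. Scaling then has weight one on $V$ and $N_0$, and weight zero on $W$.
\item A \emph{torsion module} of length $k$ is a rank $k$ vector bundle $U$ with a nilpotent endomorphism $t$. Their stack $\Tor_k$ is the completion of $\gl_k/GL_k$ along the nilpotent cone, and $\Tor=\coprod_k\Tor_k$. We put $U^\vee=\Ext^1_\O(U,\O)$, which is the dual bundle up to a loop shift.
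\end{itemize}

\subsection*{Sheaf-theoretic conventions}
\begin{itemize}
\item Functors are derived. We write $\la-\ra$ for the thick subcategory generated by a family and its loop shifts. Convolution products and their modules are considered on homotopy categories.
\item Objects $A\in\Coh(\Tor_k)$ are equivariant perfect complexes on $\gl_k$ with nilpotent support. We write $A(U)$ for the pullback of $A$ along the map classifying $U$.
\item Coherent sheaves on ind-geometric stacks are as in \cite[Sec.~2]{CW}. Other sheaves are taken in the colimit of the quasi-coherent categories of closed geometric substacks. Pushforward along a finite type map with affine diagonal satisfies base change and the projection formula \cite{DG}.
\end{itemize}

\subsection*{Coulomb categories}
\begin{itemize}
\item The stack $\cR_{G,N}/\hGO$ classifies pairs of points of $N_\O/\hGO$ identified on the punctured disk. Convolution is pullback along a map with stable coherent pullback, followed by ind-proper pushforward. The ind-scheme $\cR_{G,N}$ is a filtered union of invariant truncated closed subschemes which are proper and almost finitely presented over $N_\O$ \cite[Secs.~4.1, 5]{CW}.
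\item Suppose a group with a central cocharacter $\eta$ acts on a Noetherian scheme $X$, with $\eta$ acting trivially. Let $Y$ be the derived intersection of equivariant subbundles $V_1,V_2$ of a bundle of $\eta$-weight one. Regrade a finite-length perverse t-structure on $X$ so that tensoring with $E[-w]$ is t-exact for each bundle $E$ of $\eta$-weight $w$. Then equivariant sheaves on $Y$ have a unique t-structure for which pushforward to $V_1$, followed by restriction to the zero section, is t-exact. It is bounded and of finite length, and this functor is conservative \cite[Thm.~3.1]{CW}. Passing to limits defines $\KP_{G,N}$ \cite[Thm.~4.1]{CW}.
\item Convolution with an object of $\KP_{G,N}$ is t-exact. Exchanging the two points of $N_\O/\hGO$ is t-exact and reverses convolution \cite[Thm.~5.1, Sec.~6]{CW}. As in that paper we allow formal half-integer cohomological shifts.
\end{itemize}

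\section{Windows}\label{sec:windows}

Here we define a Hall stack $\cX$, an open substack $\cQ$, and a window $\sW\subset\Coh(\cX)$. Our aim is the following statement.

\begin{Theorem}\label{thm:window}
The subcategory $\sW$ is monoidal, and restriction $\sW\to\Coh(\cQ)$ is an equivalence.
\end{Theorem}

Section \ref{sec:nilp} treats sheaves on $\Tor$, and Section \ref{sec:quot} contains three general lemmas. The definitions and the proof are in Section \ref{sec:hall}.

\subsection{Nilpotent cones}\label{sec:nilp}
The Hall product $A*A'$ on $\Coh(\Tor)$ is the pushforward of $A(U/U_1)\otimes A'(U_1)$ from the stack of pairs $U_1\subset U$. For $\ell\in\Z^k$ put $|\ell|=\sum\ell_i$. Let $A_\ell$ be the pushforward of $\bigotimes_i(U_{i-1}/U_i)^{\ell_i}$ from the Springer resolution
\[
\{U=U_0\supset U_1\supset\dots\supset U_k=0:\ tU_{i-1}\subset U_i\}.
\]
Then $A_\ell*A_{\ell'}\cong A_{(\ell,\ell')}$ and $A_\ell^\vee\doteq A_{-\ell}[-k]$. The sheaf $A_0$ is the structure sheaf of the nilpotent cone, that is, the Koszul complex on the coefficients of the characteristic polynomial. These act nilpotently on any coherent sheaf $F$ on a stack over $\Tor_k$, so
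\begin{equation}\label{eq:nilp}
F\in\la F\otimes A_0(U)\ra .
\end{equation}
We normalize the perverse t-structure on $\Coh(\Tor_k)$ so that $A_0$ is perverse.

\begin{Proposition}[\cite{Bez}; see \cite{Ach} for the graded form]\label{prop:bez}
Up to loop shifts, the simple perverse sheaves $\IC_\chi$ on $\Tor_k$ are indexed by dominant $\chi\in\Z^k$. Each $A_\ell$ is perverse. If $\chi$ is the dominant rearrangement of $\ell$, then $\IC_\chi$ occurs once in $A_\ell$, and all other composition factors are smaller in the dominance order. Moreover $\IC_\chi$ is a quotient of $A_\ell$ for one rearrangement $\ell$ of $\chi$, and a subobject for another.
\end{Proposition}

We write $S_\chi$ for the Schur functor of highest weight $\chi$.

\begin{Lemma}\label{lem:weights}
Let $J\subset\Z$ be an interval, and let $\ell$ and dominant $\chi$ range over $J^k$. Then
\[
\la A_\ell\ra=\la\IC_\chi\ra=\la A_0\otimes S_\chi U\ra ,
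\]
and this category consists of the complexes in $\la S_\chi U\ra$ with nilpotent support.
\end{Lemma}
\begin{proof}
The first equality follows from Proposition \ref{prop:bez}. The sheaf $A_0\otimes S_\chi U$ is filtered by the $A_\ell$ with $\ell$ a weight of $S_\chi$. By \eqref{eq:nilp}, a complex in $\la S_\chi U\ra$ with nilpotent support lies in $\la A_0\otimes S_\chi U\ra$.

It remains to see that $A_\ell\in\la S_\chi U\ra$. Use the Koszul resolution of the Springer resolution inside the product of $\gl_k$ and the flag variety. By Bott's theorem, $A_\ell$ is built from bundles $S_\chi U$ with $\chi+\rho$ a rearrangement of $\ell+\rho-\beta$, where $\beta$ is a sum of distinct positive roots. All entries of $\rho-\beta$ have absolute value at most $(k-1)/2$. Hence $\chi_1\le\max\ell_i$ and $\chi_k\ge\min\ell_i$.
\end{proof}

We say that the objects of this category \emph{have weights in $J$}. By the last description, weights add under tensor products and change sign under duality. Put
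\[
I=\{1-m,\dots,-1,0\},
\]
and let $\sP\subset\Coh(\Tor)$ consist of the sheaves with weights in $I$. It is monoidal, being generated by the $A_\ell$.

Let $\delta_a\in\Coh(\Tor_a)$ be the structure sheaf of $\{t=0\}$, and set
\[
Z_-=\delta_n\otimes(\det U)^{-n},\qquad Z_+=\delta_n\otimes(\det U)^{1-n},\qquad C=Z_+*Z_- .
\]
The Koszul resolution shows that $\delta_n$ has weights in $[1-n,n-1]$. Since $m=2n$, the sheaves $Z_-$, $Z_-\otimes U$ and $Z_+$ lie in $\sP$.

\begin{Lemma}\label{lem:commute}
We have $Z_+*Z_-\doteq Z_-*Z_+$, and $Z_\pm*A_\ell\doteq A_\ell*Z_\pm$ for $\ell\in I^k$.
\end{Lemma}
\begin{proof}
We may take $k=1$. It suffices to show that $\delta_a\otimes\det^u$ and $\delta_b\otimes\det^v$ commute up to a loop shift when $a\le b$ and $|u-v|\le b-a+1$. Their two products are pushforwards of line bundles from $T^*\Gr(a,a+b)$ and $T^*\Gr(b,a+b)$. These resolve the same orbit closure, and $t:U/\ker t\to\operatorname{im}t$ identifies the line bundles over the open orbit. The boundary has codimension at least two, so it is enough that both pushforwards be maximal Cohen--Macaulay sheaves. By Grothendieck duality and transposition, this follows if $\O(j)$ has no higher cohomology on $T^*\Gr(a,a+b)$ for $j\ge a-b-1$.

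Let $U_1$ be the tautological subbundle. Then $T^*\Gr(a,a+b)$ is cut out of the total space of $\Hom(U,U_1)$ by a regular section of $\mathrm{End}(U_1)$. The Koszul complex reduces the claim to bundles $S_\chi U_1^\vee$ on the Grassmannian with $\chi_a\ge j-a+1\ge-b$. These have no higher cohomology by Bott's theorem.
\end{proof}

\subsection{Quot schemes}\label{sec:quot}
Let $E$ be a family of rank $e$ bundles on the disk over a tamely presented stack $\cY$. Let $\cV(E)\to\cY\times\Tor$ be the vector bundle of $\O$-linear maps $f:E\to U$, and let $\Quot(E)$ be the open locus where $f$ is surjective.

\begin{Lemma}\label{lem:generate}
The category $\Coh(\Quot_k(E))$ is generated by the $b\otimes A_\ell(U)$ with $b\in\Coh(\cY)$ and $\ell\in[1-e,0]^k$.
\end{Lemma}
\begin{proof}
Let $\pi$ be the base change of the Springer resolution to $\Quot_k(E)$. It has finite Tor-dimension, and its source is an iterated $\P^{e-1}$-bundle over $\cY$. By the projective bundle formula, the stated objects generate a category containing $\pi_*\pi^*F=F\otimes A_0(U)$ for each coherent $F$. Now use \eqref{eq:nilp}.
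\end{proof}

\begin{Lemma}\label{lem:vanish}
Let $b$ be a quasi-coherent sheaf on $\cY$, and let $A\in\Coh(\Tor)$ have weights greater than $-e$. Then $b\otimes A(U)$ and its restriction to $\Quot(E)$ have the same pushforward to $\cY$.
\end{Lemma}
\begin{proof}
We may assume $A=A_0\otimes S_\chi U$. The complement of $\Quot(E)$ is stratified by the substacks $\cS_s$, $s>0$, on which $f$ has image $U'$ and a cokernel $U''$ of length $s$. The stratum $\cS_s$ is regularly embedded, with normal bundle $\mathsf N=\Hom_\O(\ker f,U'')$ of rank $es$. Local cohomology along it is therefore exhaustively filtered by the pushforwards of
\begin{equation}\label{eq:loccoh}
b\otimes A(U)\otimes\det\mathsf N\otimes\Sym^j\mathsf N\,[-es],\qquad j\ge0 .
\end{equation}

The stack $\cS_s$ is the total space of $\RHom_\O(U'',U')[1]$ over $\Quot(E)\times\Tor_s$. Grade sheaves on this base by the scalars in $\Aut(U'')$. The complex $A_0(U)$ is pulled back from the base and has weight zero. The bundle $S_\chi U$ is filtered by pullbacks of weights greater than $-es$. The factor $\det\mathsf N\otimes\Sym^j\mathsf N$ has weight at least $es$, and functions along the fibers have nonnegative weight. So the pushforward of \eqref{eq:loccoh} to the base has strictly positive weights, and its pushforward along $\Tor_s$ vanishes.
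\end{proof}

The next lemma lets us pass from an ambient space to a derived zero locus in it.

\begin{Lemma}\label{lem:modules}
Let $\phi:\sD\to\sD'$ be a functor of modules over a monoidal $\infty$-category, and let $\cA$ be an algebra in the latter. Let $\sD_0\subset\sD$ be a full subcategory such that
\[
\Map(\cA^{\otimes j}\otimes F,F')\to\Map(\cA^{\otimes j}\otimes\phi F,\phi F')
\]
is an equivalence for all $j\ge0$ and $F,F'\in\sD_0$. Then $\phi$ is an equivalence from $\cA$-modules with underlying object in $\sD_0$ to $\cA$-modules with underlying object in the essential image of $\sD_0$.
\end{Lemma}
\begin{proof}
These categories of modules depend only on the full suboperads spanned by $\cA$ together with $\sD_0$, respectively $\phi(\sD_0)$. The hypothesis says that $\phi$ is an equivalence of these suboperads.
\end{proof}

\subsection{The Hall stack}\label{sec:hall}
For $\nu\ge0$ let $\Gr_H^\nu\subset\Gr_H$ be the classical closed ind-subscheme where $t^\nu hW_\O\subset W_\O$. Put
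\[
\cB=\coprod_{\nu\ge0}(\cR_{H,N_0}\times_{\Gr_H}\Gr_H^\nu)/\widehat H_\O ,
\]
and call $\nu$ the \emph{level}. Points of $\cB$ can be composed, levels being added, and this makes $\Coh(\cB)$ monoidal. A point with underlying $H$-bundles $P,P'$ determines lattices $L=W_P\supset L'=t^\nu W_{P'}$. The quotient $T=L/L'$ is a torsion module, whose length we denote by $d$. A chain of composable points gives lattices $L_0\supset L_1\supset\cdots$. To regard a later step of a chain as a point of $\cB$, we divide everything attached to it by the appropriate power of $t$. This affects only loop equivariance, and we suppress it.

\begin{Definition}
The stack $\cX$ classifies a point of $\cB$, a torsion module $U$, and an $\O$-linear map $T\to U$. The open substack where this map is surjective is $\cQ$.
\end{Definition}

We write $k$ for the length of $U$, and put $\cV=\cV(L)$ with projection $p:\cV\to\cB\times\Tor$. Then $\iota:\cX\to\cV$ is the derived zero locus of the section $f|_{L'}$ of
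\[
\cE=\Hom_\O(L',U).
\]
So $\Coh(\cX)$ is the category of modules in $\Coh(\cV)$ over $\cA=\iota_*\O_\cX$. Each $\cA^{\otimes j}$ is a finite extension of summands of the complexes $(\cE^\vee)^{\otimes s}[s]$, $s\ge0$.

Let $\cX_2$ classify two composable points of $\cB$, torsion modules $U_1\subset U$, and a filtered map $(L_1/L_2\subset L_0/L_2)\to(U_1\subset U)$. Taking the quotient and the subobject, in that order, gives $\cX_2\to\cX\times\cX$. This is a quasi-smooth map followed by a base change of the corresponding map for $\cB$, so it has coherent pullback. The map $\cX_2\to\cX$ to the total object is ind-proper. This correspondence and its analogues for longer filtrations make $\Coh(\cX)$ a monoidal category.

\begin{Definition}
Let $\sW_\cV=\la p^*(b\boxtimes A): b\in\Coh(\cB),\ A\in\sP\ra$. The window $\sW$ consists of the $X\in\Coh(\cX)$ with $\iota_*X\in\sW_\cV$.
\end{Definition}

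\begin{proof}[Proof of Theorem \ref{thm:window}]
A point of $\cX_2$ amounts to a chain in $\cB$, a pair $U_1\subset U$, a map $L_0\to U$, a nullhomotopy of $L_1\to U/U_1$, and a nullhomotopy of the resulting map $L_2\to U_1$. Forgetting the last nullhomotopy is a base change of $\iota$. Hence $\iota_*(X_1*X_2)$ is an exact functor of $X_1$ and $\iota_*X_2$. When we replace $\iota_*X_2$ by $p^*(b_2\boxtimes A_{\ell_2})$, we can forget the other nullhomotopy too, and obtain an exact functor of $\iota_*X_1$. Its value on $p^*(b_1\boxtimes A_{\ell_1})$ is a loop shift of $p^*((b_1*b_2)\boxtimes A_{(\ell_1,\ell_2)})$. Thus $\sW$ is monoidal.

For the second claim we may work over a closed geometric substack of $\cB$. If $A,A'\in\sP$, then $A^\vee\otimes A'\otimes U^{\otimes s}$ has weights greater than $-m$. Flat-locally on $\cB$ we have $\cE\cong U^{\oplus m}$. Applying Lemma \ref{lem:vanish} with coefficients $\cHom(b,b')$, we see that restriction to $\Quot(L)$ preserves $\RHom(F,F'\otimes\cE^{\otimes s})$ for $F,F'\in\sW_\cV$ and $s\ge0$. With Lemma \ref{lem:generate}, the case $s=0$ gives $\sW_\cV\cong\Coh(\Quot(L))$. Lemma \ref{lem:modules} then gives $\sW\cong\Coh(\cQ)$.
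\end{proof}

Over the identity section at level one we have $T=L/tL$. The linear maps from $T$ to a module $U$ of length $n$ with $tU=0$ form a classical closed substack of $\cX$. We again write $Z_-$ and $Z_+$ for the pushforwards of $(\det U)^{-n}$ and $(\det U)^{1-n}$ from it, and $C=Z_+*Z_-$. Since $\iota_*Z_\pm=p^*(1\boxtimes Z_\pm)$, these lie in $\sW$.

The category $\Coh(\Tor)$ acts on $\Coh(\cV)$ on the right, $F*A$ being the pushforward of $F(L\to U/U_1)\otimes A(U_1)$. The first paragraph of the proof above gives
\begin{equation}\label{eq:ambient}
\iota_*(X*C)\doteq(\iota_*X)*C,\qquad p^*(b\boxtimes A)*C\cong p^*(b\boxtimes(A*C)).
\end{equation}

\section{Reflection}\label{sec:reflection}

Let $\cX^\dagger$ classify a point of $\cB$, a torsion module $K$, and a map $K\to T$. Dualizing gives a map $T^\vee=L'^\vee/L^\vee\to K^\vee$. This identifies $\cX^\dagger$ with the stack $\cX$ built from $W^\vee$, and reverses Hall products. We transport all constructions along this identification and mark them with a dagger. The stack $\cQ^\dagger$ equals $\cQ$, since both classify exact sequences of torsion modules
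\[
0\to K\to T\to U\to0 .
\]
Theorem \ref{thm:window} therefore gives an equivalence $R:\sW\cong\Coh(\cQ)\cong\sW^\dagger$.

\begin{Theorem}\label{thm:reflection}
The equivalence $R$ is monoidal.
\end{Theorem}

We prove this by making $\Coh(\cQ)$ a bimodule.

\subsection{The two actions}
A quotient of a surjection is a surjection. So the Hall product descends to a right action $E\cdot X$ of $\Coh(\cX)$ on $\Coh(\cQ)$, with $1\cdot X=X|_\cQ$. Dually, $\Coh(\cX^\dagger)$ acts on the left.

Regard points of $\cX$ and $\cX^\dagger$ as exact triangles $K\to T\to U$ of complexes, in which $U$, respectively $K$, is a torsion module. Let $\cF_{a,b}$ classify a chain of $a+1+b$ points of $\cB$ together with a triangle filtered compatibly with it, subject to two conditions. The total triangle lies in $\cQ$. Counting from the quotient end, the first $a$ graded pieces lie in $\cX^\dagger$, the next lies in $\cQ$, and the last $b$ lie in $\cX$.

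Let $[Y|E|X]$ be obtained by pulling $Y\boxtimes E\boxtimes X$ back to $\cF_{1,1}$ and pushing it forward to $\cQ$. The correspondence for $(Y\cdot E)\cdot X$ is the open substack where the quotient formed by the first two pieces lies in $\cQ$. The correspondence for $Y\cdot(E\cdot X)$ is the one where the subobject formed by the last two does.

\begin{Lemma}\label{lem:flop}
For $Y\in\sW^\dagger$, $E\in\Coh(\cQ)$ and $X\in\sW$, the restriction maps
\[
(Y\cdot E)\cdot X\longleftarrow[Y|E|X]\longrightarrow Y\cdot(E\cdot X)
\]
are isomorphisms.
\end{Lemma}
\begin{proof}
By duality it is enough to treat the right-hand map. For the subquotient triangle over $L_i\supset L_j$, let $M_{ij}$ be the fiber of the map from $L_i$ to its third term. Then $M_{12}$ and $M_{03}$ are lattices, and we have maps
\begin{equation}\label{eq:cospan}
M_{12}\longrightarrow M_{02}\longleftarrow M_{03}
\end{equation}
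with fiber product $M_{13}$. Their cones are the module $K$ of the first piece and the module $U$ of the third.

Let $\cG$ classify the chain in $\cB$, the middle piece, and a diagram \eqref{eq:cospan} in which $M_{03}$ is a bundle and both cones are torsion modules. Such a diagram gives maps $f:M_{12}\to U$ and $K\to M_{12}[1]$. It determines $M_{23}$ and $M_{01}$ by pullback to $L_2$ and pushout to $L_1$. The remaining data in a point of $\cF_{1,1}$ are nullhomotopies of $L_3\to U$ and $K\to L_0[1]$. Thus $\cF_{1,1}\to\cG$ is a base change of $\iota^\dagger\times\iota$. The open substack in question is the locus where $f$ is surjective.

The stack $\cQ$ is ind-closed in the stack $\mathrm{Lat}$ of points of $\cB$ with a lattice in $L\otimes\K$. We may therefore test the claim after pushing forward to $\mathrm{Lat}$. The map $\cF_{1,1}\to\mathrm{Lat}$ factors through the map $\cG\to\mathrm{Lat}$ recording $M_{03}$. By the definition of the windows, we are reduced to sheaves on $\cG$ of the form
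\[
E'\otimes A(U)\otimes A'(K^\vee).
\]
Here $E'$ depends only on the chain and the middle piece, and $A,A'$ have the form $A_0\otimes S_\chi$ with entries of $\chi$ in $I$. We must show that the local cohomology of this sheaf along each stratum $\cG_s$, $s>0$, has zero pushforward to $\mathrm{Lat}$. Here $\cG_s$ is the preimage of the stratum $\cS_s\subset\cV(M_{12})$ from Lemma \ref{lem:vanish}.

On $\cG_s$ let $M'$ be the fiber of $M_{02}\to U''$. This map is surjective and factors through $K$. Hence $M_{12}\to M'\leftarrow M_{03}$ is a point of the open locus $\cG_0$, with cones $K'=\ker(K\to U'')$ and $U'$. Conversely, this point and an extension of $U''$ by $M'$ recover the original one. So $\cG_s$ is the total space of $\RHom_\O(U'',M')[1]$ over $\cG_0\times\Tor_s$, and $\cG_s\to\mathrm{Lat}$ factors through $\cG_0$.

Now count weights for the scalars in $\Aut(U'')$, as in Lemma \ref{lem:vanish}. The factor $A(U)$ contributes weights greater than $-ms$. Since $K^\vee$ is an extension of $K'^\vee$ by $U''^\vee$, the factor $A'(K^\vee)$ contributes nonnegative weights. The normal directions contribute at least $ms$, and functions along the fibers have nonnegative weight. The total is positive, so the pushforward to $\cG_0$ vanishes.
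\end{proof}

\subsection{Associativity}
Lemma \ref{lem:flop} gives a natural isomorphism $\alpha_{Y,E,X}:(Y\cdot E)\cdot X\to Y\cdot(E\cdot X)$.

\begin{proof}[Proof of Theorem \ref{thm:reflection}]
We check the two pentagon axioms for a bimodule. Number the pieces in $\cF_{1,2}$ from $1$ to $4$. Let $\cU_J$ be the open substack where the subquotient formed by the pieces in $J$ lies in $\cQ$. Then $\cU_{12}\subset\cU_{123}$ and $\cU_{234}\subset\cU_{23}$. Pushing $Y\boxtimes E\boxtimes X_1\boxtimes X_2$ forward from $\cU_{12}$, $\cU_{123}\cap\cU_{23}$ and $\cU_{234}$ gives
\[
((Y\cdot E)\cdot X_1)\cdot X_2,\qquad(Y\cdot(E\cdot X_1))\cdot X_2,\qquad Y\cdot((E\cdot X_1)\cdot X_2).
\]
By base change, $\alpha_{Y,E,X_1}\cdot X_2$ is the zigzag of restrictions from $\cU_{123}$. Likewise $\alpha_{Y,E\cdot X_1,X_2}$ is the zigzag from $\cU_{23}$, and $\alpha_{Y,E,X_1*X_2}$ is the zigzag from all of $\cF_{1,2}$. Restriction is transitive, so the last is the composite of the first two. The other pentagon is dual.

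The left action now gives a monoidal functor from $\sW^\dagger$ to the right $\sW$-linear endofunctors of $\Coh(\cQ)$. By Theorem \ref{thm:window} this right module is free on $1$, so these endofunctors form $\sW$. The resulting functor sends $Y$ to the object $X$ with $1\cdot X\cong Y\cdot1$, and is therefore $R^{-1}$.
\end{proof}

\section{Localization}\label{sec:localization}

Write $\sC=\Coh^{\hGO}(\cR_{G,N})$, and let $\widetilde\sC=\bigoplus_{\nu\in\Z}\sC$ with its graded product. We now recover this category from the window.

\begin{Theorem}\label{thm:loc}
There is a monoidal functor $\Phi:\Coh(\cX)\to\widetilde\sC$ preserving levels, with $\Phi(Z_\pm)$ invertible. The functors $\Phi(-)*\Phi(C)^{-r}$ induce an equivalence
\[
\colim\big(\sW\xrightarrow{*C}\sW\xrightarrow{*C}\cdots\big)\xrightarrow{\ \sim\ }\widetilde\sC .
\]
\end{Theorem}

The functor, defined in Section \ref{sec:Phi}, sees only torsion modules with at most $n$ generators. We show in Sections \ref{sec:estimate} and \ref{sec:compare} that convolution with $C^r$ moves the resulting error into loop weights tending to $-\infty$. Section \ref{sec:locproof} completes the proof.

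\subsection{From Hall to Coulomb categories}\label{sec:Phi}
Let $\cT^+$ classify a point of $\cB$, a rank $n$ bundle $V$ on the disk, a map $L\to V$, and a sublattice $V'\subset V$. Setting $U=V/V'$ gives a flat map $\phi:\cT^+\to\cV$. Its base change $\phi:\cR^+\to\cX$ classifies in addition a lift of $L'\to V$ to $V'$.

Points of $\cR^+$ compose. Intermediate lattices correspond to filtrations of $U$, so composable pairs are classified by $\cX_2\times_\cX\cR^+$, and similarly for longer chains. By flat base change $\phi^*$ is monoidal.

A point of $\cR^+$ of level $\nu$ gives the point $(L\to V,\ t^{-\nu}L'\to t^{-\nu}V')$ of $\cR_{G,N}/\hGO$. This is an ind-closed immersion compatible with composition, so pushforward along it is monoidal, as in \cite[Sec.~7.3]{CW}. We let $\Phi$ be $\phi^*$ followed by this pushforward. The objects $\Phi(Z_\pm)$ are the unit in level one, twisted by powers of $\det(V/tV)$. They are thus invertible.

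Let $\tau$ replace $(L',V')$ by $(tL',tV')$. Convolution with $\phi^*Z_\pm$ is $\tau_*$ up to a twist by a line bundle of the kind just mentioned. The colimit of the levels of $\cR^+$ along $\tau$ is $\cR_{G,N}/\hGO$. Indeed, their images exhaust $\Gr_G$. The equation defining $\cR_{G,N}$ takes values in $\Hom_\O(L',(V'\otimes\K)/V')$, which is the union of the bundles $\Hom_\O(L',t^{-s}V/V')$. Hence
\begin{equation}\label{eq:colimR}
\widetilde\sC\cong\colim\big(\Coh(\cR^+),\ *\,\phi^*C\big).
\end{equation}

\subsection{A weight estimate}\label{sec:estimate}
Let $U_\lambda$ be the torsion module of Jordan type $\lambda$. Give a block of size $a$ the loop weights $-\frac{a-1}2,\dots,\frac{a-1}2$. This makes the point $U_\lambda$ fixed by loop rotation. Its automorphism group has Lie algebra of nonnegative loop weights. The normal space $\mathsf N_\lambda=\Ext^1_\O(U_\lambda,U_\lambda)$ to its orbit has negative loop weights. Let $i_\lambda$ be the inclusion of this orbit.

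\begin{Lemma}\label{lem:estimate}
Fix $\ell,\ell'\in I^k$ and put $\cF_r=(A_\ell*C^r)^\vee\otimes(A_{\ell'}*C^r)$ for $r\ge1$. It is supported on the orbits $\lambda\le\lambda^0$, where $\lambda^0=(2r+k,2r,\dots,2r)$ has $n$ parts. The complex $i_\lambda^!\cF_r$ lies in nonnegative degrees. Its loop weights are at most
\[
\begin{cases}c-r(|\ell'|-|\ell|)&\text{if $\lambda$ has $n$ parts,}\\ c-r(|\ell'|-|\ell|)-r&\text{if $\lambda$ has more than $n$ parts,}\end{cases}
\]
where $c$ is independent of $r$ and $\lambda$.
\end{Lemma}
\begin{proof}
Below $O(1)$ is bounded independently of $r$ and $\lambda$. By Lemma \ref{lem:commute},
\[
A_\ell*C^r\doteq F:=Z_+^r*A_\ell*Z_-^r,\qquad A_{\ell'}*C^r\doteq F':=Z_-^r*A_{\ell'}*Z_+^r .
\]
The opposite orders are essential. The sheaves $F,F'$ are pushforwards of line bundles $\cL,\cL'$ from the cotangent bundle of the flag variety of type $(n^r,1^k,n^r)$. This is a semismall resolution of the closure of the orbit $\lambda^0$, which gives the support claim.

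\emph{Step 1: reduction to graded flags.} Let $\Sigma$ be the Slodowy slice at $U_\lambda$, and $\widetilde\Sigma$ its preimage in the resolution. The latter is smooth of some dimension $2\epsilon$, with a symplectic form of loop weight one, and its fibers over $\Sigma$ have dimension at most $\epsilon$. The loop action contracts $\Sigma$. Its fixed points on $\widetilde\Sigma$ are the graded flags in $U_\lambda$. For a line bundle $\cL$, let $w(\cL)$ be its largest loop weight at a fixed point.

Filter $R\Gamma(\widetilde\Sigma,\cL)$ by local cohomology along the Bia\l ynicki-Birula strata. Functions along a stratum have nonnegative weight, and normal vectors have positive weight. So all loop weights in $R\Gamma(\widetilde\Sigma,\cL)$ are at least $-w(\cL^{-1})$. Functions on $\Sigma$ have nonnegative weights, so the same bound holds for $i_\lambda^*F$. This complex also lies in degrees at most $\epsilon$. Applying both bounds to the Grothendieck dual of $F'|_\Sigma$, we find that $i_\lambda^!F'$ lies in degrees at least $\epsilon$ and has loop weights at most $w(\cL')-\epsilon$. Therefore
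\[
i_\lambda^!(F^\vee\otimes F')=\RHom(i_\lambda^*F,i_\lambda^!F')
\]
lies in nonnegative degrees and has loop weights at most $w(\cL^{-1})+w(\cL')$.

\emph{Step 2: weights at a graded flag.} Let $U''\subset U'$ be the terms of lengths $nr$ and $nr+k$. Let $h_1,\dots,h_k$ be the loop weights of the lines between them, and let $h=\max|h_i|$, or $h=0$ if $k=0$. Since $\det U_\lambda$ has weight zero, each of $\cL^{-1}$ and $\cL'$ has the weight of $\det U''$ plus a fixed linear form in the $h_i$. The same is true with $\det U'$ in place of $\det U''$.

Let $\sigma(\lambda)$ be the sum of the positive loop weights of $U_\lambda$. The determinant of any graded subspace has weight at most $\sigma(\lambda)$. Suppose $h_i=h>0$ for some $i$. Then $U''$ does not contain the weight $h$ space. Multiplication by $t$ is surjective between consecutive nonnegative weights, so $U''$ contains none of the spaces of positive weights $h,h-1,\dots$. Thus $\det U''$ has weight at most $\sigma(\lambda)-h^2/2$. Suppose instead $h_i=-h<0$. Multiplication by $t$ is injective in negative weights, so $U'$ meets each of the spaces of negative weights $-h,1-h,\dots$. Then $\det U'$ has weight at most $\sigma(\lambda)-h^2/2$. In either case the quadratic term absorbs the linear form, and
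\[
w(\cL^{-1})+w(\cL')\le2\sigma(\lambda)+O(1).
\]

\emph{Step 3: the loop shifts.} We determine the shift between $\cF_r$ and $F^\vee\otimes F'$ at $U_{\lambda^0}$, where there is one flag of each type. For $F$ and $F'$ we have $U''=\ker t^r$ and $h_i=O(1)$. So $\cL^{-1}\otimes\cL'$ has weight $2\sigma(\lambda^0)+O(1)$. For $A_\ell*C^r$ and $A_{\ell'}*C^r$, the $k$ lines have weights $-r+O(1)$. So the ratio of their line bundles has weight $-r(|\ell'|-|\ell|)+O(1)$. The loop weights of $i_\lambda^!\cF_r$ are therefore at most
\[
2\sigma(\lambda)-2\sigma(\lambda^0)-r(|\ell'|-|\ell|)+O(1).
\]

Finally, $8\sigma(\lambda)\le\sum\lambda_i^2$, with equality up to $O(1)$ for $\lambda^0$. The function $\sum\lambda_i^2$ increases with the dominance order, which gives the first bound. If $\lambda\le\lambda^0$ has more than $n$ parts, it is dominated by the partition obtained from $\lambda^0$ by moving one box from row $n$ to row $n+1$. This move lowers $\sum\lambda_i^2$ by at least $4r-2$, which gives the second bound.
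\end{proof}

\subsection{Comparison of morphisms}\label{sec:compare}
Fix a truncated closed substack $\cB_\alpha\subset\cB$ which is proper and almost finitely presented over $N_{0,\O}/\widehat H_\O$. Convolution with $C^r$ changes the base only by raising the level. We can thus work over $\cB_\alpha$ throughout, with $\cE$ replaced by $\cE_r=\Hom_\O(t^{2r}L',U)$.

\begin{Proposition}\label{prop:compare}
For $F,F'\in\sW_\cV$ over $\cB_\alpha$, let $\Delta_{r,j}$ be the fiber of the map induced by $\phi^*$ on
\[
\RHom\big(F*C^r,\ (F'*C^r)\otimes\cE_r^{\otimes j}\big).
\]
The complexes $\Delta_{r,j}$ are bounded below uniformly in $r$ and $j$. For fixed $j$ and $e$, we have $H^e(\Delta_{r,j})=0$ when $r\gg0$.
\end{Proposition}
\begin{proof}
Both claims pass to cones and summands. So let $F=p^*(b\boxtimes A_\ell)$ and $F'=p^*(b'\boxtimes A_{\ell'})$ with $\ell,\ell'\in I^k$. Filter $\cF_r$ by local cohomology along the orbits, and then by order of pole. Since $p$ and $\phi$ are flat, $\Delta_{r,j}$ is built by extensions and filtered colimits from the global sections over $\cB_\alpha\times B\Aut(U_\lambda)$ of
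\begin{equation}\label{eq:pieces}
\cHom(b,b')\otimes\big(i_\lambda^!\cF_r\otimes\Sym^s\mathsf N_\lambda\otimes\cE_r^{\otimes j}\otimes\cI_\lambda\big),\qquad s\ge0.
\end{equation}
Here $\cI_\lambda$ is the fiber of $p_*\O\to(p\phi)_*\O$, formed over the orbit. The factor in parentheses lies in nonnegative degrees, and its cohomology sheaves are flat. This proves the first claim, and allows us to commute global sections with the colimits.

Only the part invariant under scalars in $\Aut(U_\lambda)$ contributes. This selects the part of $\cI_\lambda$ of polynomial degree $i=j+|\ell'|-|\ell|$. The loop weights of $U_\lambda$ have absolute value at most $r+k/2$. Hence $\Hom_\O(L,U)^\vee$ and $\cE_r$ have loop weights at most $r+k/2$ and $-r+k/2$, where we count $L/tL$ and $L'/tL'$ as having weight zero.

If $\lambda$ has more than $n$ parts, its preimage in $\cT^+$ is empty. The relevant part of $\cI_\lambda$ is then $\Sym^i\Hom_\O(L,U)^\vee$, with loop weights at most $i(r+k/2)$.

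If $\lambda$ has $n$ parts, they are all at least $2r$. Write $U_\lambda=V/V'$ with $V$ graded. Then $V'$ has loop weights at least $r$. The kernel of the surjection $\Aut(V'\subset V)\to\Aut(U_\lambda)$ is $\Gamma=1+\Hom_\O(V,V')$, whose Lie algebra has loop weights at least $2r$. We have
\[
(p\phi)_*\O=R\Gamma\big(\Gamma,\Sym\,\Hom_\O(L,V)^\vee\big),
\]
computed by the Chevalley--Eilenberg complex. Modulo its subcomplex $\Sym\,\Hom_\O(L,U)^\vee$, every term involves a factor $\Hom_\O(L,V')^\vee$ or $(\mathrm{Lie}\,\Gamma)^\vee$. So the relevant part of $\cI_\lambda$ has loop weights at most $i(r+k/2)-2r$.

In both cases, Lemma \ref{lem:estimate} shows that the relevant part of the parenthesis in \eqref{eq:pieces} has loop weights at most $c+(i+j)k/2-r$. It depends on $\cB_\alpha$ through a representation of $GL(L)\times GL(L')$. The composition factors of this representation occur in $(L/tL)^{\otimes i}\otimes(L'/tL')^{\vee\otimes j}$, which does not depend on $r$ or $\lambda$.

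Only finitely many cohomology sheaves of $\cHom(b,b')$ affect $H^e$. Tensor these with the fixed bundle just displayed and forget equivariance. Their cohomology is finitely generated over $\C[N_{0,\O}]$, which has nonpositive loop weights, so its loop weights are bounded above. Taking group cohomology for $H_\O$ and $\Aut(U_\lambda)$ does not raise loop weights. For $r\gg0$ there is therefore nothing of loop weight zero in degree $e$.
\end{proof}

\subsection{Inverting $C$}\label{sec:locproof}

\begin{proof}[Proof of Theorem \ref{thm:loc}]
By \eqref{eq:colimR}, we must show that $\phi^*$ induces an equivalence of colimits. It suffices to do this over each $\cB_\alpha$.

Fix finitely many objects $F$ of $\sW_\cV$. By Proposition \ref{prop:compare}, when $r\gg0$ the complexes $\Delta_{r,s}[-s]$ lie in degrees at least two for all $s\ge0$. The uniform bound handles large $s$, and the vanishing handles the finitely many others. By the Koszul filtration of $\cA^{\otimes j}$, the objects $F*C^r$ then satisfy the hypothesis of Lemma \ref{lem:modules}. Together with \eqref{eq:ambient}, this proves full faithfulness. It also reduces essential surjectivity to that of
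\begin{equation}\label{eq:ambcolim}
\colim(\sW_\cV,*C)\to\colim(\Coh(\cT^+),*C).
\end{equation}
Indeed, once the sheaf underlying an $\cA$-module lifts to $\sW_\cV$, the lemma lifts its module structure after further convolutions with $C$.

The functor \eqref{eq:ambcolim} is fully faithful, so its image is thick. The stack $\cT^+$ is $\Quot(V)$ over a pro-vector bundle on $\cB_\alpha\times BGL_{n,\O}$. Coherent sheaves on such a bundle are generated by pullbacks from its base. By Lemma \ref{lem:generate}, $\Coh(\cT^+)$ is therefore generated by the objects
\[
F=b\otimes S_\chi(V/tV)\otimes A_\ell(U),\qquad\ell\in[1-n,0]^k .
\]
Write $\bar V=V/tV$. The two filtrations of $V/tV'$ give $\det(V'/tV')\doteq\det\bar V$. Hence
\[
F*C^r\doteq S_\chi\bar V\otimes(\det\bar V)^{r-2nr}\otimes\tau_*^{2r}(b\otimes A_\ell(U)).
\]
Let $D\in\sP$ be a product of $2r$ factors, of which $u$ equal $Z_-\otimes U$, $v$ equal $Z_+$, and the rest equal $Z_-$. Then
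\[
\phi^*p^*(b\boxtimes(D*A_\ell))\doteq\bar V^{\otimes u}\otimes(\det\bar V)^{v-2nr}\otimes\tau_*^{2r}(b\otimes A_\ell(U)).
\]
Choose $u,a\ge0$ such that $S_\chi\bar V$ is a summand of $\bar V^{\otimes u}\otimes(\det\bar V)^{-a}$. Taking $r$ large and $v=r-a$ shows that $F*C^r$ is a summand of an object in the image.
\end{proof}

\section{S-duality}\label{sec:S}

We can now construct the equivalence. Put $\sC^\dagger=\Coh^{\hGO}(\cR_{G,N^\dagger})$.

\begin{Theorem}\label{thm:S}
There is a t-exact monoidal equivalence $S:\sC\to\sC^\dagger$ which commutes with loop and Koszul shifts and fixes the Wilson lines of $H$.
\end{Theorem}

Section \ref{sec:construct} deduces an equivalence from the preceding results. Sections \ref{sec:tstr} and \ref{sec:texact} prove that it is t-exact.

\subsection{Construction}\label{sec:construct}

\begin{Lemma}\label{lem:universal}
A monoidal functor $\sW\to\sD$ which makes $C$ invertible factors through a monoidal functor $\widetilde\sC\to\sD$. The underlying functor of this extension is unique up to isomorphism.
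\end{Lemma}
\begin{proof}
The equivalence of Theorem \ref{thm:loc} is one of left $\sW$-modules. So the category of left $\sW$-linear functors $\widetilde\sC\to\sD$ is the limit of copies of $\sD$ under multiplication by $C$. Evaluation at $1$ identifies it with $\sD$, which gives uniqueness. Right multiplication on $\widetilde\sC$ makes it a left $\widetilde\sC$-module. This action extends that of $\sW$ and commutes with right multiplication by $\sD$. It therefore defines the required monoidal functor.
\end{proof}

Apply Section \ref{sec:localization} to $W^\vee$, replace $V$ by $V^\vee$, and exchange the two points in the space of triples. This gives a monoidal functor $\Phi^\dagger:\sW^\dagger\to\widetilde\sC^\dagger$ with the same universal property for $C^\dagger$.

The restrictions of $Z_\pm$ and $Z_\pm^\dagger$ to $\cQ$ are line bundles on the same Grassmannian $\Gr(n,L/tL)$. They are the same powers of $\det U$ and $\det K^\vee$. Since $\det U\otimes\det K\cong\det(L/tL)$, the object $R(Z_\pm)$ is $Z_\pm^\dagger$ twisted by a character of $\widehat H_\O$. Hence $\Phi^\dagger R(C)$ and $\Phi R^{-1}(C^\dagger)$ are invertible. Theorem \ref{thm:reflection} and Lemma \ref{lem:universal} give mutually inverse monoidal functors between $\widetilde\sC$ and $\widetilde\sC^\dagger$. The first is given by
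\begin{equation}\label{eq:S}
\Phi(X)*\Phi(C)^{-r}\longmapsto\Phi^\dagger(RX)*\Phi^\dagger(RC)^{-r}.
\end{equation}
It is thus triangulated and preserves levels. The integer $d-2k$ vanishes on $C$, so it defines an additive function on the components of $\cR_{G,N}$. Shifting by an additive function is a monoidal operation.

\begin{Definition}
The equivalence $S$ is the restriction of \eqref{eq:S} to level zero, shifted by $[(d-2k)(n-1)/2]$.
\end{Definition}

\subsection{The t-structure on the window}\label{sec:tstr}
Let $\eta$ act with weight one on $N_0$ and $U$. Over $\Gr^\nu_H$ times the formal neighborhood of the nilpotent cone, $\cV$ and $\cX$ are presented by derived intersections of bundles of $\eta$-weight one. For $\cX$, add the graph and the zero section of $\Hom_\O(L,U)\to\cE$ to the bundles defining $\cR_{H,N_0}$. The construction recalled in Section \ref{sec:conv} gives bounded t-structures on $\Coh(\cB)$, $\Coh(\cV)$ and $\Coh(\cX)$. The functor $\iota_*$ is t-exact and conservative.

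The Quot scheme of length $k$ quotients of $\O^n$ is smooth over $\Tor_k$, and its reduced locus has dimension $k(n-1)$. The preimage of a nilpotent orbit is empty or a single orbit of the same codimension. By base change,
\begin{equation}\label{eq:Phiexact}
\Phi[k(n-1)/2]\ \text{ is t-exact.}
\end{equation}

Let $\varrho:\cQ\to\cB$ be the projection. It is a base change of a partial Grothendieck--Springer map, so it is proper and $\varrho^!\doteq\varrho^*$. For $b\in\Coh(\cB)^\heartsuit$ put
\[
D(b,\ell)=\varrho^*b\otimes A_\ell(U)[-|\ell|].
\]

\begin{Lemma}\label{lem:tstr}
The t-structure on $\Coh(\cX)$ restricts to $\sW\cong\Coh(\cQ)$. For $E\in\Coh(\cQ)$:
\begin{enumerate}
\item $E\in\sW^{\ge0}$ if and only if $\Ext^{<0}(D(b,\ell),E)=0$ for all $b$ and all $\ell\in[1-m,0]^k$;
\item $E\in\sW^{\le0}$ if and only if $\Ext^{<0}(E,D(b,\ell))=0$ for all $b$ and all $\ell\in[1,m]^k$.
\end{enumerate}
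\end{Lemma}
\begin{proof}
The objects $p^*(b\boxtimes\IC_\chi)[-|\chi|]$ with $b$ simple lie in the heart and generate $\Coh(\cV)$. They satisfy Schur's lemma. Indeed, the summand $\Sym^i$ of $p_*\O$ contributes to their $\Ext$ groups only in degrees at least $i$, and for $i=0$ the K\"unneth formula applies. They are therefore the simple objects. By Lemma \ref{lem:weights}, $\sW_\cV$ is generated by a set of simple objects. So it is stable under truncation, and hence so is $\sW$.

By Proposition \ref{prop:bez}, each simple object of $\sW_\cV$ is both a quotient and a subobject of objects $F=p^*(b\boxtimes A_\ell)[-|\ell|]$ of the heart with $\ell\in I^k$. These objects thus detect both halves of the t-structure. We may compute the $\Ext$ groups on $\Quot(L)$. There $\iota^*F=D(b,\ell)$, which gives (1). Also
\[
\iota^!F=\iota^*F\otimes\det\cE\,[-mk]\doteq D\big(b\otimes\det(L'/tL')^{-k},\ \ell+(m,\dots,m)\big),
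\]
which gives (2).
\end{proof}

\subsection{Exactness}\label{sec:texact}
The comparison of t-structures comes down to a vanishing theorem on the Springer resolution. For $\ell\in\Z^d$ let $\|\ell\|$ be the sum of the distances from the $\ell_i$ to the set $\{0,1\}$.

\begin{Lemma}\label{lem:amplitude}
The complex $A_\ell$ on $\gl_d$ is represented by a bounded complex of equivariant vector bundles in degrees at most $\|\ell\|$.
\end{Lemma}
\begin{proof}
By taking a minimal graded resolution, it suffices to bound the degrees of the fiber $A_\ell|_0$. We use induction on the sum of the positive entries of $\ell$, and then on the position of the first positive entry.

Suppose there are no positive entries. On $\cV(\O^d)$ with $k=d$, consider the Koszul complex of $f|_{t\O^d}$, tensored with $A_\ell^\vee\otimes\det U$. Its terms have weights greater than $-d$. On $\Quot(\O^d)$ the Koszul complex resolves the reduced point $U=\O^d/t\O^d$. By Lemma \ref{lem:vanish}, $(A_\ell|_0)^\vee$ is therefore built from the $GL(U)$-invariants of
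\[
R\Gamma(\gl_d,A_{-\ell})[-d]\otimes\Lambda^s(\C^d\otimes U^\vee)[s]\otimes\det U\otimes\Sym^i(\C^d\otimes U^\vee).
\]
The center forces $s+i=d-|\ell|$, so these lie in degrees at least $d-s\ge|\ell|$. Thus $A_\ell|_0$ lies in degrees at most $-|\ell|=\|\ell\|$.

Suppose $\ell_1>0$. The Koszul complex of the surjection $U\to U/U_1$ expresses $A_\ell$ as an extension of the objects $\Lambda^iU\otimes A_{\ell-ie_1}[i-1]$ with $i\ge1$. Since $\|\ell-ie_1\|\le\|\ell\|+i-1$, induction applies.

Otherwise let $a\le0<j$ be adjacent entries, with $j$ the first positive one. Apply Proposition \ref{prop:bez} in rank two. It shows that $A_{(a,j)}$ is an extension of $A_{(j,a)}$ and of objects $A_\mu[e]$, where $e\ge-1$ and $\mu=(a+s,j-s)$ with $0<s<j-a$. Indeed, the two perverse sheaves have the same top composition factor, and each lower simple is an extension of such $A_\mu[e]$ with $e\ge0$. We have $\|\mu\|\le\|(a,j)\|-1$, directly for $s=1$ and by convexity and symmetry for the other $s$. Replacing $(a,j)$ by $(j,a)$ or by $\mu$ either lowers the sum of the positive entries, or preserves it and moves the first positive entry to the left. Induction applies again.
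\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:S}]
We first show that $\sW$ and $\sW^\dagger$ induce the same t-structure on $\Coh(\cQ)$. Let $\ell\in[1-m,0]^k$ and $j\in[1,m]^{d-k}$, and let $\bar\jmath$ be $j$ in reverse order. We have
\[
A_j(K^\vee)^\vee\doteq A_{\bar\jmath}(K)[k-d],\qquad \varrho_*\big(A_\ell(U)\otimes A_{\bar\jmath}(K)\big)\cong A_{(\ell,\bar\jmath)}(T).
\]
Put $\mu=(\ell,\bar\jmath)$, so that $\|\mu\|=-|\ell|+|j|-(d-k)$. Adjunction gives, up to a loop shift of $b$,
\[
\RHom\big(D(b,\ell),D^\dagger(b',j)\big)\cong\RHom\big(b\otimes A_\mu(T)[\,\|\mu\|\,],\ b'\big).
\]
Tensoring with a vector bundle of scaling weight zero is t-exact on $\Coh(\cB)$. By Lemma \ref{lem:amplitude}, the right side thus has no cohomology in negative degrees. Part (2) of Lemma \ref{lem:tstr} for $\sW^\dagger$ gives $D(b,\ell)\in\sW^{\dagger,\le0}$. Part (1) for $\sW$ then gives $\sW^{\dagger,\ge0}\subset\sW^{\ge0}$. The reverse inclusion holds by symmetry, so $R$ is t-exact.

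The object $C$ is a shift of an object of the heart, and $RC$ is the same shift of one. Now \eqref{eq:S}, \eqref{eq:Phiexact} and its counterpart for $K$, which has length $d-k$, show that $S$ is t-exact.

All our functors commute with loop and Koszul shifts. The Wilson lines of $H$ come from the locus $T=U=K=0$, where $R$ is the identity.
\end{proof}

\section{Examples}\label{sec:examples}

It remains to see what $S$ does to Wilson lines of $GL_n$. The formula for $R(Z_\pm)$ shows that it takes $\det V$ to $\det W\otimes\det V^{-1}$, up to shifts. The fundamental representation behaves differently.

\begin{Proposition}\label{prop:wilson}
For $n\ge2$, the simple object $S(V)$ has magnetic charge $(1,0,\dots,0,-1)$.
\end{Proposition}
\begin{proof}
The construction is symmetric under duality, so we may instead treat $S^{-1}(V^\vee)$. Up to invertible Wilson lines and shifts, $V^\vee$ is $\Phi^\dagger(Z_-^\dagger\otimes K^\vee)$. So we must find the magnetic charge of $\Phi(X)$, where $X\in\sW$ extends the bundle $K^\vee\otimes(\det U)^{-n}$ on $\Gr(n,W)\subset\cQ$. Everything lies over the identity section of $\cB$, and we work there.

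We compute the class of $\iota_*X$. Classes on $\cV$ give symmetric Laurent polynomials in the characters $u_1,\dots,u_n$ of $U$. Their coefficients involve the characters $w_a$ of $W$ and the loop character $q$. For dominant $\chi$, the class of $A_\chi$ is a Hall--Littlewood polynomial, so it is a nonzero multiple of the Schur function $s_\chi$ plus lower terms. Hence a class is determined by its polynomial, and it comes from $\sW_\cV$ exactly when its degrees in each $u_i$ lie in $I$.

Put $\Delta(u)=\prod_{i,j}(1-qu_i/u_j)$, and let $\hat u_i$ denote the variables other than $u_i$. The class of $Z_-\otimes U^\vee$, with the linear dual, is
\[
f=\Delta(u)\prod_ju_j^{-n}\sum_iu_i^{-1}.
\]
Consider also the variety of pairs $U_1\subset U$ defining $\delta_1*(\delta_{n-1}\otimes\det^{1-n})$, and impose the condition that $L\to U/U_1$ vanish. The resulting sheaf on $\cV$ restricts to zero on $\Quot(L)$. Its class is
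\[
g=(1-q)\sum_i\Delta(\hat u_i)\prod_{a=1}^{2n}\Big(1-\frac{w_a}{u_i}\Big)\prod_{j\ne i}u_j^{1-n}\,\frac{1-qu_j/u_i}{1-u_j/u_i}.
\]
Both $f$ and $g$ have degrees in $[-2n,0]$ in $u_1$. Their coefficients of $u_1^{-2n}$ are $(-1)^{n-1}$ and $\det W$, respectively, times
\[
(1-q)\,q^{n-1}\,\Delta(\hat u_1)\prod_{j>1}u_j^{1-n}.
\]
So $f+(-1)^n(\det W)^{-1}g$ comes from $\sW_\cV$, and it has the same restriction to $\Quot(L)$ as $f$. On the Grassmannian $[K^\vee]=[W^\vee]-[U^\vee]$. Since $\sW_\cV\cong\Coh(\Quot(L))$, we conclude that up to a power of $q$
\[
[\iota_*X]=[W^\vee][Z_-]-f-(-1)^n(\det W)^{-1}g .
\]

Pull this class back to $\cT^+$ and restrict it to the zero section. The first two terms are supported at $V'=tV$. The last is pushed forward from a convolution variety which resolves the closure of $\Gr_{(2,1,\dots,1,0)}$. On the open orbit it is a unit times $\prod_a(1-w_a/u)$, where $u$ is the class of $U/U_1$, so it is nonzero there. Passing from $V'$ to $t^{-1}V'$ turns this orbit into $\Gr_{(1,0,\dots,0,-1)}$.

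On the other hand, by \cite[Thm.~4.1]{CW} a simple object of magnetic charge $\lambda$ gives a class supported on the closure of $\Gr_\lambda$. Its restriction to $\Gr_\lambda$ is the class of a nonzero bundle times an Euler class of nonzero scaling weight, and is therefore nonzero. The magnetic charge of $\Phi(X)$ is thus $(1,0,\dots,0,-1)$.
\end{proof}

\end{document}
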